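\documentclass{amsart}
\usepackage{amssymb}
\title{On desingularization by iterated F-blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\AA{\mathbb A}
\def\FF{\mathbb F}
\def\ZZ{\mathbb Z}
\def\Zp{\mathbb{Z}_{>0}}
\def\Znn{\mathbb{Z}_{\ge 0}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\FB}{FB}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\length}{length}

\begin{document}

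\begin{abstract}
The $e$-th F-blowup of a variety in positive characteristic is the universal
flattening of its $e$-th Frobenius morphism. Yasuda asked whether an iteration of
F-blowups leads to a smooth variety. We prove that every surface is
desingularized by finitely many F-blowups, without normalizations or any other
operation. There is even one sequence of exponents which works for all surfaces
in all positive characteristics. In arbitrary dimension and for arbitrary
exponents, we prove that the center of every divisorial valuation eventually
becomes a smooth point.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic
$p>0$. By a theorem of Kunz \cite{Kunz}, $X$ is smooth exactly when
$\cO_X^{1/p^e}$ is flat over $\cO_X$ for some, or every, $e>0$. Yasuda
\cite{Y-flat} proposed to improve singularities by making this module flat with a
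blowup.

\begin{defn}
The \emph{$e$-th F-blowup} $\FB_e(X)\to X$ is the universal birational flattening
of $\cO_X^{1/p^e}$. For positive integers $e_1,e_2,\dots$, the
\emph{F-blowup tower} of $X$ with these \emph{exponents} is
\[
X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots,\qquad X_n:=\FB_{e_n}(X_{n-1}).
\]
\end{defn}

One F-blowup with large exponent desingularizes curves, normal toric surfaces
\cite{Y-flat} and F-regular surfaces \cite{Hara}. In general one is not enough.
The sequence $\FB_1(X),\FB_2(X),\dots$ is monotone if $X$ is F-pure
\cite{Y-mono}, but even for F-pure surfaces it may consist of singular varieties
and fail to stabilize \cite{HSY}. What remains of the desingularization problem
is \cite[Question 1.4]{Y-flat}: does an F-blowup tower reach a smooth variety?

The answer is affirmative for curves \cite{Y-flat}. The closest result to ours is
due to Hara, Sawada and Yasuda \cite[Corollary 3.3]{HSY}, who settled the case of
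normal surfaces with rational singularities. There all members of the tower are
normal and are dominated by the minimal resolution. Both properties fail for
other surfaces. A normal surface may even acquire a curve of singular points on
each of its F-blowups (Example \ref{ex-nonnormal}). So nonnormal surfaces must be
treated at every stage. Our main theorem covers all surfaces.

\begin{thm}\label{thm-surface}
One can attach to each surface $X$ a positive integer $\varepsilon(X)$ so that
the following holds. If an F-blowup tower of a surface satisfies
$e_{n+1}\ge\varepsilon(X_n)$ for infinitely many $n$, then $X_n$ is smooth for
$n\gg0$. In particular, every surface is desingularized by finitely many
F-blowups.
\end{thm}

The integer $\varepsilon(X)$ is given in Definition \ref{def-epsilon}. The
exponents can also be fixed in advance, without looking at the surface.

\begin{cor}\label{cor-universal}
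There is a function $\phi:\Zp\to\Zp$ with the following property. If
\[
e_{n+1}\ge\phi(e_1+\dots+e_n)
\]
for infinitely many $n$, then for every algebraically closed field of positive
characteristic and every surface over it, the F-blowup tower with exponents
$e_1,e_2,\dots$ reaches a smooth surface.
\end{cor}

Such a sequence gives a desingularization procedure in which no center is chosen
and no normalization is taken. Like each F-blowup, the procedure leaves the smooth
locus unchanged and commutes with \'etale morphisms. For comparison,
Spivakovsky's desingularization of complex surfaces by Nash blowups \cite{Spi}
normalizes at every step, and iterated Nash blowups can fail from dimension three
on \cite{CDLL4,CDLL3}.

One ingredient of the proof is a local uniformization theorem which needs no
assumption on the dimension or on the exponents.

\begin{thm}\label{thm-divisorial}
Consider any F-blowup tower of a variety $X$ of any dimension. Let $w$ be a
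divisorial valuation having a center on $X$. Then for $n\gg0$, the local ring of
$X_n$ at the center of $w$ is regular.
\end{thm}

It was asked in \cite{CDY} whether essential divisors appear on a single high
F-blowup. This is false in dimension four \cite{CKY}. For iterated F-blowups we
obtain:

\begin{cor}\label{cor-essential}
Let $E$ be a prime divisor over $X$. Suppose either that $E$ is not birationally
ruled, or that $\dim X\le3$ and $E$ appears as a divisor on every resolution of
$X$. Then in every F-blowup tower, $E$ appears as a divisor on $X_n$ for $n\gg0$.
\end{cor}

Theorem \ref{thm-divisorial} reduces Theorem \ref{thm-surface} to surfaces which
birationally dominate a smooth one. This step is modeled on Hironaka's reduction
for Nash blowups \cite{Hir}, although the proof is different. The main work is then
to control the nonnormal loci. We prove a bound for the conductor of the blowup of
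a surface at a module (Proposition \ref{prop-conductor}). It shows that after one
F-blowup with large exponent, all later conductors contain the ideal of a reduced
toroidal boundary. A singular point which persists must then have a toric
normalization, and one more large exponent makes it normal.

We do not know whether the condition on the exponents in Theorem
\ref{thm-surface} can be dropped, for instance whether $e_1=e_2=\dots=1$ always
works.

\subsection*{Outline of the paper}
Section \ref{sec-prelim} collects known facts and defines $\varepsilon(X)$.
Theorem \ref{thm-divisorial} and Corollary \ref{cor-essential} are proved in
Section \ref{sec-divisorial}. Section \ref{sec-conductor} contains the bound for
conductors, and Section \ref{sec-toric} treats modules on toric surfaces. These
are combined in Section \ref{sec-surface} to prove Theorem \ref{thm-surface}.
Corollary \ref{cor-universal} is deduced in Section \ref{sec-universal}.

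\subsection*{Conventions}
Varieties are integral, separated and of finite type over $k$. A surface is a
variety of dimension two, normal or not. The function field is denoted by $K$ and
normalization by a tilde. The letter $q$ stands for a power of $p$, and
$q_n:=p^{e_n}$. A divisorial valuation is the $\ZZ$-valued valuation given by a
prime divisor on a normal birational model. Its center is understood as a
scheme-theoretic point.

\section{Preliminaries}\label{sec-prelim}

Let $R$ be a Noetherian domain with fraction field $K$, and let $M$ be a finitely
generated torsion-free $R$-module of rank $r>0$. For an integral scheme $Y$
birational over $\Spec R$, the torsion-free pull-back of $M$ is the subsheaf
$\cO_YM$ of $M\otimes K$. The \emph{blowup at $M$}, written $\Bl_M$, is the
universal such $Y$ on which $\cO_YM$ is locally free. We use two descriptions of
it; see \cite{Vil} or \cite[\S 2.1]{HSY}.
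\begin{itemize}
\item A surjection $R^N\to M$ embeds $\Bl_M$ as a closed subscheme of the
Grassmannian of rank $r$ quotients of $R^N$.
\item $\Bl_M$ is the blowup of the fractional ideal $\det M$, the image of
$\bigwedge^rM$ in $\bigwedge^r(M\otimes K)\cong K$.
\end{itemize}
We have $\det(M\oplus M')=\det M\cdot\det M'$, so $\Bl_{M\oplus M'}$ dominates
$\Bl_M$. By definition $\FB_e(\Spec R)=\Bl_{R^{1/q}}$ with $q=p^e$. An F-blowup is
an isomorphism over the smooth locus.

Besides the existence of resolutions of surfaces \cite{Lip78}, we need the
following facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(S\arabic{enumi})}
\item In a two-dimensional regular local ring, a product of integrally closed
ideals is integrally closed. Hence the blowup of a nonzero integrally closed ideal
is normal \cite[Appendix 5]{ZS}.
\item A normal surface singularity which birationally dominates a smooth point is
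rational. A rational surface singularity has finite class group, and a line bundle
on its resolution with degree zero on every exceptional curve is trivial
\cite[1.2, 17.1, 12.1]{Lip69}.
\item Every F-blowup tower of a (normal) rational surface singularity reaches the
minimal resolution \cite[Corollary 3.3]{HSY}.
\item For a normal toric surface and $e\gg0$, the $e$-th F-blowup is the minimal
resolution \cite{Y-flat}.
\end{enumerate}

We put $u^\infty:=0$ in the next lemma and later.

\begin{lem}\label{lem-one-branch}
Let $O$ be a two-dimensional regular local ring with regular parameters $u,v$. If
$vO^r\subset M\subset O^r$, then $M\cong\bigoplus_{i=1}^r(v,u^{a_i})$ with
$0\le a_i\le\infty$, and $\Bl_M$ is normal.
\end{lem}

\begin{proof}
Apply the theory of elementary divisors to the submodule $M/vO^r$ of $(O/v)^r$ and
lift the resulting basis. The ideals $(v,u^a)$ are integrally closed, so (S1)
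applies.
\end{proof}

The next proof combines the length comparison which Yasuda used to separate
analytic branches \cite{Y-flat} with the test element argument of tight closure
theory \cite{HH}.

\begin{prop}\label{prop-normalization}
For any variety $X$ and $e\gg0$, the F-blowup $\FB_e(X)$ dominates $\tilde X$. It
is then the blowup of $\tilde X$ at $\cO_{\tilde X}\cO_X^{1/p^e}$.
\end{prop}

\begin{proof}
We may assume $X=\Spec R$, of dimension $d$. Take $0\ne c\in R$ with
$c\tilde R\subset R$. By Noether normalization, $R/cR$ is generated by finitely
many elements, say $N$, over a polynomial ring in at most $d-1$ variables. Hence
the $R$-module $R^{1/q}/c^{1/q}R^{1/q}$ is generated by $Nq^{d-1}$ elements.

Let $q=p^e>N$ and let $(A,\fm_A)$ be a local ring of $\FB_e(X)$. The $A$-algebra
$B:=AR^{1/q}$ is free of rank $q^d$, while $B/c^{1/q}B$ has fewer than $q^d$
generators over $A$. So $c^{1/q}\notin\fm_AB$, and $c^{1/q}$ belongs to an
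$A$-basis of $B$. For $f\in\tilde R$ we have $fc^{1/q}=(f^qc)^{1/q}\in B$, whence
$f\in A$. The last assertion follows from the universal properties.
\end{proof}

\begin{defn}\label{def-epsilon}
Let $X$ be a surface and $\fc\subset\cO_{\tilde X}$ its conductor. Let $L(X)$ be
the least positive integer $L$ with $(\sqrt\fc)^L\subset\fc$. Let $N(X)$ be the
least common multiple of the orders of the class groups of
$\hat\cO_{\tilde X,x}$, where $x$ runs over the rational singular points of
$\tilde X$; it is $1$ if there is no such point. We define $\varepsilon(X)$ as the
least positive integer such that for all $e\ge\varepsilon(X)$,
\[
\FB_e(X)\text{ dominates }\tilde X\quad\text{and}\quad p^e>N(X)L(X).
\]
\end{defn}

\section{Proof of Theorem \ref{thm-divisorial}}\label{sec-divisorial}

Let $d=\dim X$ and let $R_n$ be the local ring of $X_n$ at the center of $w$. The
union $R:=\bigcup_nR_n$ is a local ring with fraction field $K$, which we do not
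yet know to be Noetherian. Let $\fm$ be its maximal ideal and $\kappa$ its residue
field. We have $w\ge1$ on $\fm$.

\emph{Step 1: $R^{1/q}$ is flat over $R$ for arbitrarily large $q$.}
The $R$-module $B_n:=R\cdot R_{n-1}^{1/q_n}$ is free, because
$R_nR_{n-1}^{1/q_n}$ is free over $R_n$. Choose an infinite set of indices along
which $q_n$ is constant or strictly increasing. Along it the $B_n$ increase, so
their union is flat. In the first case the union is $R^{1/q}$ for some $q>1$. In
the second it is $R^{1/p^\infty}$. This ring is then faithfully flat over both $R$
and $R^{1/p}$, so $R^{1/p}$ is flat over $R$. In both cases the claim follows by
composition.

\emph{Step 2: $R$ is normal.}
Let $f=a/b$, with $a,b\in R$, be integral over $R$. There is $0\ne c\in R$ with
$cf^j\in R$ for all $j\ge0$. Take $q>w(c)$ as in Step 1. By flatness,
\[
c^{1/q}\in(bR^{1/q}:_{R^{1/q}}a)=(bR:_Ra)R^{1/q}.
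\]
Since $w(c)/q<1$, the ideal $(bR:_Ra)$ is not contained in $\fm$. So $f\in R$.

\emph{Step 3: $\hat R:=\varprojlim R/\fm^j$ is a regular local ring.}
Fix $q>1$ as in Step 1. In a flat module over a local ring, elements which are
independent modulo the maximal ideal are linearly independent. Hence
\[
\dim_\kappa R^{1/q}/\fm R^{1/q}\le[K^{1/q}:K]=q^d,
\]
and the ring $R/\fm^{[q]}$ is Artinian. Thus $\fm^{[q]}$ contains a power of
$\fm$. As $\fm^{[q]}\subset\fm^2$, the space $\fm/\fm^2$ has finite dimension.
Therefore $\hat R$ is a Noetherian local ring whose maximal ideal $\hat\fm$
satisfies $\hat R/\hat\fm^j=R/\fm^j$ \cite[Chap.\ 0, 7.2.7 and 7.2.8]{EGA}. For
every $j$, the $q$-th power map
\[
\hat R/\hat\fm^j=R/\fm^j\longrightarrow R/(\fm^{[q]})^j=\hat R/(\hat\fm^{[q]})^j
\]
is flat by base change. By the local criterion of flatness, the $q$-th power map
of $\hat R$ is flat. So $\hat R$ is regular by Kunz's theorem.

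\emph{Step 4: $\dim\hat R\ge h:=d-\trdeg_k\kappa$.}
The residue field of $w$ has transcendence degree $h-1$ over $\kappa$. So there are
$f_1,\dots,f_h\in\fm$ with a common value $a$ such that the residues of
$f_2/f_1,\dots,f_h/f_1$ are algebraically independent over $\kappa$. Put
$\fa_j:=\{f\in R\mid w(f)\ge j\}\supset\fm^j$. The monomials of degree $l$ in the
$f_i$ are independent in $\fa_{al}/\fa_{al+1}$. Hence
$\length R/\fm^{al}\ge\binom{l+h-1}{h}$ for all $l$, which proves the claim.

\emph{Step 5: conclusion.}
Let $S_n$ be the localization of $\tilde R_n$ at the center of $w$. By Step 2,
$R_n\subset S_n\subset R$. The field $\kappa$ lies in the residue field of $w$, so
it is finitely generated over $k$. Hence for $n\gg0$ the ring $S_n$ has residue
field $\kappa$ and dimension $h$, and its maximal ideal spans $\fm/\fm^2$. Then
$\hat S_n\to\hat R$ is surjective. Since $\hat S_n$ is a domain of dimension $h$,
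this map is an isomorphism by Step 4. So $S_n$ is regular.

For $m\ge n$, the birational extension $S_n\subset S_m$ induces an isomorphism of
completions. It is therefore faithfully flat, and $S_n=S_m$. Thus $R=S_n$. This
ring is essentially of finite type over $k$, so $R_m=R$ for $m\gg0$. The theorem
is proved.

\begin{proof}[Proof of Corollary \ref{cor-essential}]
Take $n$ so large that $X_n$ is regular at the center of $E$, and suppose that the
center has codimension at least two. Then $E$ is birationally ruled by Abhyankar's
theorem \cite{Abh}. If $\dim X\le3$, then $X_n$ has a resolution which is an
isomorphism over its smooth locus \cite{CP}, and $E$ is not a divisor on it. Each
conclusion contradicts the corresponding assumption.
\end{proof}

\section{On the conductor of the blowup at a module}\label{sec-conductor}

We first show by examples that F-blowups create nonnormal points.

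\begin{ex}[A normal surface all of whose F-blowups are singular along a curve]
\label{ex-nonnormal}
Let $p=2$ and $R=k[x,y,z]/(z^2+x^4y+xy^4)$, which has an isolated singularity. Put
$s=x^{1/2}$ and $t=y^{1/2}$. Then $z=x^2t+y^2s$, so
$R\subset k[s,t]\subset R^{1/2}$. For $q>1$ the Cohen--Macaulay ring $R^{1/q}$ is
free over $k[s,t]$. Hence, as for any Frobenius sandwich \cite{HS}, every F-blowup
with $e>0$ is the blowup at the $R$-module $k[s,t]$. We have $t=a+bs$ with
$a=z/x^2$ and $b=y^2/x^2$. So the chart on which $1,s$ form a basis has coordinate
ring
\[
R[a,b]=k[x,a,b]/(a^4+x^2(b+b^4)).
\]
It is singular along $x=a=0$.
\end{ex}

\begin{ex}[Small exponents can produce any blowup]
Fix $q=p^e>1$. Let $\fa\subset k[x,y]$ be an $(x,y)$-primary ideal and
$R=k+\fa^{[q]}$. Then $R^{1/q}\cong R\oplus\fa^{\oplus(q^2-1)}$. If $\fa\cO_Y$ is
invertible, then $x,y\in\cO_Y$, since they multiply it into itself. So
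$\FB_e(\Spec R)$ is the blowup of $\AA^2$ at $\fa$.
\end{ex}

The following proposition is our tool for bounding such conductors.

\begin{prop}\label{prop-conductor}
Let $(R,\fm)$ be a two-dimensional Noetherian local domain with residue field $k$,
and $M\ne0$ a finitely generated torsion-free $R$-module. Put $Y=\Bl_M$ and
$\cE=\cO_YM$. Let $\cJ\subset K$ be a coherent $\cO_Y$-module such that
\[
H^1(Y,\cJ)=0\quad\text{and}\quad H^0(Y,\cJ\cE)\subset M.
\]
Then $\cJ\subset\cO_Y$.
\end{prop}

\begin{proof}
The fibers of $Y\to\Spec R$ have dimension at most one, so $H^1$ is right exact on
coherent sheaves.

Suppose $\cJ\not\subset\cO_Y$. Then there are a closed point $y$ and a subsheaf
$\cJ'$ with $\cJ\cap\cO_Y\subset\cJ'\subset\cJ$ and $\cJ/\cJ'\cong k(y)=k$. Choose
generators $m_1,\dots,m_N$ of $M$ such that $m_1,\dots,m_r$ give a basis of the
fiber $\cE(y)$ and the others vanish in it. They define an exact sequence of
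locally free sheaves
\[
0\to\cK\to\cO_Y^N\to\cE\to0
\]
and a commutative diagram whose horizontal arrows are connecting homomorphisms:
\[
\begin{array}{ccc}
k^N&\longrightarrow&H^1(\cJ')^N\\
\downarrow&&\downarrow\\
\cE(y)&\longrightarrow&H^1(\cJ'\cE).
\end{array}
\]
Since $\cE$ is locally free, $\cJ\cE\cap\cE=(\cJ\cap\cO_Y)\cE\subset\cJ'\cE$. By
assumption, every global section of $\cJ\cE$ is therefore a section of $\cJ'\cE$.
So the lower arrow is injective. The map $k\to H^1(\cJ')$ is surjective because
$H^1(\cJ)=0$, and it is nonzero by the diagram. Thus $H^1(\cJ')=k$, and the kernel
of the right arrow is $0\oplus k^{N-r}$.

Let $\lambda_1,\dots,\lambda_r:\cK\to\cO_Y$ be the first $r$ coordinates. By what
we have just seen, each $\lambda_i$ induces the zero map
$H^1(\cJ'\otimes\cK)\to H^1(\cJ')$. Also $\fm$ annihilates $H^1(\cJ')$. Put
\[
\fa:=\fm\cO_Y+\lambda_1(\cK)+\dots+\lambda_r(\cK).
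\]
Right exactness gives $H^1(\cJ'/\fa\cJ')=H^1(\cJ')\ne0$.

On the other hand, a closed point $y'$ of $V(\fa)$ satisfies
$\cK(y')=0\oplus k^{N-r}=\cK(y)$. Since $Y$ is embedded in the Grassmannian,
$y'=y$. So $\cJ'/\fa\cJ'$ is supported at one point and has no $H^1$, a
contradiction.
\end{proof}

The following special case is of a known type; compare \cite{Hara,GI}.

\begin{cor}\label{cor-complete}
Suppose in addition that $R$ is regular. Let $Z\to\Spec R$ be a composite of point
blowups which dominates $\Bl_M$. If $H^0(Z,\cO_ZM)=M$, then $\Bl_M$ is normal.
\end{cor}

\begin{proof}
Let $\cJ$ be the direct image of $\cO_Z$ on $\Bl_M$. Then
$H^1(\cJ)\subset H^1(Z,\cO_Z)=0$, and the proposition applies.
\end{proof}

\section{The toric case}\label{sec-toric}

Let $\Lambda\cong\ZZ^2$ be a lattice and $\sigma$ a two-dimensional strongly convex
rational cone in the dual space. Put $S:=k[[\sigma^\vee\cap\Lambda]]$, so that
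$S^{1/q}=k[[\sigma^\vee\cap\frac1q\Lambda]]$. Let $\nu$ be the order of the class
group of $S$. We call a monomial \emph{interior} if its exponent lies in the
interior of $\sigma^\vee$. Let $J\subset S$ be the ideal generated by the interior
monomials. The aim of this section is the following result, in which $M$ need not
be generated by monomials.

\begin{prop}\label{prop-toric}
Let $q>\nu$ and let $M$ be an $S$-module with
\[
S+J^{1/q}\subset M\subset S^{1/q}.
\]
Then $\Bl_M$ is normal.
\end{prop}

We begin with the ideals which will occur as determinants.

\begin{lem}\label{lem-ideal}
In $k[[u,v]]$, let $\fb_i=(v,u^{a_i})$ and $h_i=\alpha_iu^{a_i}+\beta_iv$ for
finitely many $i$, where $0\le a_i\le\infty$ and $\alpha_i,\beta_i\in k$. Put
$\fb=\prod_i\fb_i$ and $\fb^{(i)}=\prod_{j\ne i}\fb_j$. Then the ideal
\[
I:=u\fb+\sum_ih_i\fb^{(i)}
\]
is integrally closed.
\end{lem}

\begin{proof}
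Write $\fm=(u,v)$. We have $I\subset\fb$, and $\fb$ is integrally closed by (S1).
So assume $I\ne\fb$. If $a_i$ is $0$ or $\infty$, then $\fb_i$ is principal and
$h_i\fb^{(i)}$ is $0$ or $v\fb$. We divide by these principal factors and discard
their indices. Thus we may assume $1\le a_1\le\dots\le a_n<\infty$, provided that we
allow an additional summand $v\fb$ in $I$.

The ideal $\fb$ is minimally generated by the monomials
\[
V_l:=u^{a_1+\dots+a_l}v^{n-l},\qquad 0\le l\le n.
\]
Let $V_l^{(i)}$, $0\le l\le n-1$, be the corresponding generators of $\fb^{(i)}$.
Comparing exponents, we find
\begin{equation}\label{eq-V}
\begin{aligned}
vV_l^{(i)}&=V_l&&\text{if }a_i\ge a_{l+1},&\qquad vV_l^{(i)}&\in u\fb&&\text{otherwise},\\
u^{a_i}V_l^{(i)}&=V_{l+1}&&\text{if }a_i\le a_{l+1},&u^{a_i}V_l^{(i)}&\in u\fb&&\text{otherwise}.
\end{aligned}
\end{equation}

Suppose first that $\alpha_i\beta_i\ne0$ for some $i$. The ideal
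$(h_i)+u\fb_i=(h_i,u^{a_i+1})$ contains $\fm\fb_i$. It is integrally closed, since
$h_i,u$ are regular parameters. So $I':=(h_i,u^{a_i+1})\fb^{(i)}$ is integrally
closed and $\fm\fb\subset I'\subset I$. Modulo $\fm\fb$, the element
$h_iV_l^{(i)}$ equals
\[
\beta_iV_l,\qquad\beta_iV_l+\alpha_iV_{l+1}\qquad\text{or}\qquad\alpha_iV_{l+1},
\]
according as $a_{l+1}$ is less than, equal to or greater than $a_i$. These $n$
elements are independent in the $(n+1)$-dimensional space $\fb/\fm\fb$. Hence $I'$
has colength at most one in $\fb$, and $I=I'$.

Otherwise $I$ is a monomial ideal, and so is its integral closure
$\bar I\subset\fb$. The monomials of $\fb$ outside $u\fb$ are $V_1,\dots,V_n$ and
powers of $v$. Reduction modulo $u$ shows that a power of $v$ in $\bar I$ lies in
$I$. Suppose $V_l\in\bar I\setminus I$. The exponent of $V_l$ lies on the compact
boundary of the Newton polygon of $\fb$. It is thus a convex combination of
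exponents of monomials of $I$ on one compact edge of that polygon. Hence there is
$j<l$ with $V_j\in I$ and $a_{j+1}=\dots=a_{l+1}$. As $V_j\notin\fm\fb$, it is one
of the generators in \eqref{eq-V} of some nonzero ideal $h_i\fb^{(i)}$. If
$\beta_i\ne0$, then $a_i\ge a_{j+1}=a_{l+1}$. If $\alpha_i\ne0$, then
$a_i\le a_j\le a_l$. In both cases \eqref{eq-V} gives $V_l\in h_i\fb^{(i)}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-toric} for $\nu=1$]
Here $S=k[[u,v]]$, and $S^{1/q}$ has the basis $u^{a/q}v^{b/q}$, $0\le a,b<q$. The
module $M$ contains $1$ and the basis elements with $a,b>0$. It also contains
$vu^{a/q}$ and $uv^{b/q}$ for $a,b>0$. So $M$ is the direct sum of a free module
and a module $M'$ generated by the columns of a block matrix
\[
\begin{pmatrix}v\,\mathbf 1&0&A\\0&u\,\mathbf 1&B\end{pmatrix},
\]
where $A$ and $B$ are $(q-1)\times m$ matrices over $k[[u]]$ and $k[[v]]$
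respectively, for some $m>0$. Up to a nonzero factor, $\det M'$ is generated by $1$
and the minors of all sizes of
\[
H:=\begin{pmatrix}A/v\\B/u\end{pmatrix}.
\]
These do not change under transposition. So $\Bl_M=\Bl_L$, where $L\subset S^m$ is
generated by $uvS^m$ and the columns of $u\,{}^tA$ and $v\,{}^tB$.

Let $L_1\subset u\,k[[u]]^m$ and $L_2\subset v\,k[[v]]^m$ be the spans of these two
sets of columns. Then
\[
L=\{\xi\in S^m\mid\xi(u,0)\in L_1,\ \xi(0,v)\in L_2\},
\]
because such a $\xi$ differs from $\xi(u,0)+\xi(0,v)$ by an element of $uvS^m$. Let
$Z$ be a composite of point blowups dominating $\Bl_L$. A global section of
$\cO_ZL$ lies in $S^m$, and its restrictions to the strict transforms of the two
axes lie in $L_1$ and $L_2$. So it lies in $L$, and Corollary \ref{cor-complete}
applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-toric} for $\nu>1$]
Let $Z\to\Spec S$ be the minimal resolution. Its toric boundary is a chain
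$\Delta=E_0+\dots+E_{s+1}$, where $E_1,\dots,E_s$ are the exceptional curves and
$s\ge1$. The corresponding primitive vectors satisfy
\begin{equation}\label{eq-rays}
w_{i-1}+w_{i+1}=b_iw_i,\qquad b_i=-E_i^2\ge2\qquad(1\le i\le s).
\end{equation}
Grouping monomials by the classes $t\in\frac1q\Lambda/\Lambda$ of their exponents,
we get $S^{1/q}=\bigoplus_tF_t$. Each $F_t$ is reflexive of rank one.

\emph{Step 1: $\Bl_M$ dominates $Z$.}
Use $(w_0,w_{s+1})$ to embed $\Lambda$ in $\ZZ^2$, with index $\nu$. Every
reflexive module of rank one is isomorphic to the module whose monomials have
exponents in $\Znn^2\cap((a,b)+\Lambda)$, for some $(a,b)\in\ZZ^2$. The second
projection of $\Lambda$ is surjective and $(\nu,0)\in\Lambda$. So
$(qa+c,qb+1)\in\Lambda$ for some $c$ with $1\le c\le\nu<q$. If $t$ is the class of
$(a+c/q,b+1/q)$, then $F_t$ is isomorphic to the given module and all its monomials
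are interior. So $F_t\subset M$, and $F_t$ is a direct summand of $M$.

Thus every reflexive module of rank one is a summand of $M$. Applied to
$S^{1/q'}$ for large $q'$, the same argument and (S4) show that $Z$ is the blowup at
the direct sum of these modules. Hence $\Bl_M$ dominates $Z$, and it is the blowup
of $Z$ at $\cM:=\cO_ZM$. Moreover each $\cO_ZF_t$ is invertible.

\emph{Step 2: points other than nodes of $\Delta$.}
Let $u,v$ be the toric coordinates at a node $E_i\cap E_{i+1}$. The monomial $uv$
has value $1$ under $w_i$ and $w_{i+1}$. By \eqref{eq-rays}, it has value at least
$1$ under every $w_j$. So $uv\in J$ and $J\cO_Z=\cO_Z(-\Delta)$. For the locally
free sheaf $\cF:=\cO_ZS^{1/q}$, the inclusion $JS^{1/q}\subset M$ gives
\[
\cF(-\Delta)\subset\cM\subset\cF.
\]
By Lemma \ref{lem-one-branch}, $\Bl_M$ is normal except possibly over the nodes.

\emph{Step 3: nodes of $\Delta$.}
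Let $O=k[[u,v]]$ be the complete local ring of $Z$ at a node. Since $s\ge1$, we may
name the coordinates so that the curve $u=0$ is exceptional. Its vector $w$ lies in
the interior of $\sigma$. Write $OF_t=O\mu_t$ with a monomial $\mu_t\in F_t$, and
put $F^0:=\bigoplus_tk[[u]]\mu_t$. Let $Q\subset OM$ be the $O$-module generated by
all the $uv\mu_t$ and by those $v\mu_t$ which lie in $OJ^{1/q}$.

We claim that every monomial of $S^{1/q}$ lies in $F^0$ or in $Q$, with at most one
exception, which has the form $v\mu_t$. Only the monomials $v^b\mu_t$ with $b\ge1$
need attention. The exponents of $\mu_t,v\mu_t,\dots,v^b\mu_t$ then lie on the
segment cut out of $\sigma^\vee$ by a level line of $w$. All points of this segment
other than its two ends are interior. So $v^b\mu_t\in Q$, unless $b=1$ and the
exponents of $\mu_t$ and $v\mu_t$ are the two ends. Distinct level lines give
segments of distinct lengths, so this happens for at most one $t$. The claim
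follows.

Put $M_0:=OM\cap F^0$. By the claim, $OM$ is generated by $Q$, $M_0$ and one more
element $g\in F^0+vF^0$, possibly zero. Put $M_1:=M_0+\{\xi\in F^0\mid v\xi\in Q\}$.
This $k[[u]]$-module lies between $uF^0$ and $F^0$, and
\[
OM=OM_0+vOM_1+Og,\qquad ug\in M_0+vM_1.
\]
Choose a basis $(\eta_i)$ of $M_1$ over $k[[u]]$ such that $M_0$ is spanned by the
$u^{a_i}\eta_i$, with $0\le a_i\le\infty$. In the notation of Lemma \ref{lem-ideal},
\[
OM_0+vOM_1=\bigoplus_i\fb_i\eta_i,\qquad ug=\sum_ih_i'\eta_i,
\]
where $h_i'$ is congruent modulo $u\fb_i$ to some $h_i=\alpha_iu^{a_i}+\beta_iv$
with $\alpha_i,\beta_i\in k$. Computing the determinant in the basis $(\eta_i)$, we
obtain
\[
u\cdot\det(OM)=u\fb+\sum_ih_i\fb^{(i)}.
\]
By Lemma \ref{lem-ideal} and (S1), the blowup of this ideal is normal. Normality
descends along faithfully flat morphisms, so $\Bl_M$ is normal over the node.
\end{proof}

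\section{Proof of Theorem \ref{thm-surface}}\label{sec-surface}

Call an index $n$ \emph{good} if $e_{n+1}\ge\varepsilon(X_n)$. We assume that there
are infinitely many good indices and that every $X_n$ is singular, and derive a
contradiction.

Singular points of $X_{n+1}$ map to singular points of $X_n$. For fixed $n$, the
images in $X_n$ of the singular loci of the $X_m$, $m\ge n$, form a decreasing
sequence of nonempty closed sets, which stabilizes. These stable images map onto
one another. So there are closed singular points $x_n\in X_n$ with
$x_{n+1}\mapsto x_n$. Since normalization has finite fibers, there are also
compatible points $\tilde x_n\in\tilde X_n$ over them. Put
\[
R_n:=\cO_{X_n,x_n},\qquad S_n:=\cO_{\tilde X_n,\tilde x_n},\qquad
M_n:=S_nR_n^{1/q_{n+1}}\subset S_n^{1/q_{n+1}}.
\]
Let $Y_n\to\Spec S_n$ be the blowup at $M_n$. Then $S_{n+1}$ is a local ring of
$\tilde Y_n$. If $n$ is good, then $R_{n+1}$ is a local ring of $Y_n$, by
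Proposition \ref{prop-normalization}.

Since all the $x_n$ are singular, Theorem \ref{thm-divisorial} says:
\begin{quotation}
(*) a divisorial valuation has center $x_n$ for only finitely many $n$.
\end{quotation}

\begin{lem}\label{lem-dominate}
Let $A$ be the local ring of a closed point of a birational model of $X$, and
suppose that $S_n$ dominates $A$ for $n\gg0$. Let $T\to\Spec A$ be a resolution.
Then for $n\gg0$, the ring $S_n$ dominates the local ring of a closed point of $T$.
\end{lem}

\begin{proof}
Consider the closure of the graph of $\Spec S_n\dashrightarrow T$. If its fiber over
$\tilde x_n$ contains a curve, then some curve in the closed fiber of $T$ has center
$x_n$. By (*), this does not happen for $n\gg0$. The rational map is then a morphism
by Zariski's main theorem.
\end{proof}

Apply the lemma to $A=R_0$, and recall that $S_n\subset R_{n+1}$ for good $n$. After
discarding an initial part of the tower, we may assume that $0$ is a good index and
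that $R_0$ dominates the local ring $O$ of a smooth closed point of a birational
model. By (S2) and (S3), \emph{no $R_n$ is normal}. This is the statement which we
shall contradict.

\subsection*{Toroidal curves}
By a \emph{model} we mean a scheme $W$ obtained from $\Spec O$ by one or more point
blowups. Its reduced closed fiber is a tree of smooth rational curves with normal
crossings, and $H^1(W,\cO_W)=0$. Let $A$ be one of the rings $R_n$ and $S_n$. It is
the local ring of a closed point of some projective birational $O$-scheme $V$. If a
model $W$ dominates such a $V$, we put
\[
W_A:=W\times_V\Spec A,
\]
which is a resolution of $\Spec A$.

Fix a model $W^0$ for which $W^0_{R_0}$ is defined, and let $\Delta^0$ be the reduced
closed fiber of $W^0$. From now on all models are assumed to dominate $W^0$. Call a
curve on a model \emph{toroidal} if its valuation is that of a component of
$\Delta^0$, or is monomial with respect to the two branches at a node of $\Delta^0$.
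Let $\Delta=\Delta_W$ be the sum of the toroidal curves on $W$. When a node of
$\Delta$ is blown up, $\Delta$ is replaced by its reduced total transform. When any
other point is blown up, it is replaced by its strict transform.

In particular $\Delta$ is always connected, reduced and proper over $k$. So
$O\to H^0(\cO_\Delta)=k$ is surjective, and $H^1(W,\cO_W(-\Delta))=0$. The first
higher direct image of $\cO_W(-\Delta)$ on $V$ has finite support, and $H^2$ vanishes
on $V$. The Leray spectral sequence therefore gives
\begin{equation}\label{eq-vanishing}
H^1(W_A,\cO(-\Delta))=0.
\end{equation}
We define an ideal of $\tilde A$ by
\[
J(A):=H^0(W_A,\cO(-\Delta)).
\]
It does not depend on $W$, since under a point blowup the new $\Delta$ lies between
the strict and the total transform of the old one. We have $J(S_n)=J(R_n)S_n$.

\begin{lem}\label{lem-conductor}
For every $n\ge1$, we have $J(R_n)\subset R_n$.
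\end{lem}

\begin{proof}
Let $n\ge0$ and $q=q_{n+1}$. If $n\ge1$, assume the lemma for $n$. We prove it for
$n+1$. Let $Y=\Bl_{R_n^{1/q}}$, and choose $W$ so that $W_{R_n}$ and $W_{R_{n+1}}$
are defined and there is a morphism $g:W_{R_n}\to Y$. We claim that
\begin{equation}\label{eq-power}
H^0(W_{R_n},\cO(-q\Delta))\subset R_n.
\end{equation}
For $n\ge1$ the left side lies in $J(R_n)$, so this holds by assumption.

Let $n=0$, and let $C\subset\Spec\tilde R_0$ be the reduced fiber over the closed
point of $\Spec O$. Each localization of $\tilde R_0$ at a maximal ideal dominates
$O$ and differs from it. So $C$ has pure dimension one by Zariski's main theorem,
and its components are components of $\Delta^0$. Away from this fiber, the local
rings of $\Spec R_0$ are local rings of $\Spec O$. So the conductor $\fc$ of $R_0$
satisfies $V(\fc)\subset C$. The semilocal ring $\tilde R_0$ has only rational
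singularities, and its local class groups inject into those of the completions. Hence
$N(X_0)C$ is the divisor of some $c\in\tilde R_0$. Then $c\in\sqrt\fc$, so
$c^{L(X_0)}\in\fc$. Since $q>N(X_0)L(X_0)$, every element of the left side of
\eqref{eq-power} is a multiple of $c^{L(X_0)}$ in $\tilde R_0$. The claim follows.

Put $\cJ:=g_*\cO(-\Delta)$. By \eqref{eq-vanishing}, $H^1(Y,\cJ)=0$. If $f$ is a
global section of $\cJ R_n^{1/q}$, then $f^q$ is a global section of
$\cO(-q\Delta)$. So $f\in R_n^{1/q}$ by \eqref{eq-power}. Proposition
\ref{prop-conductor} gives $\cJ\subset\cO_Y$. The stalk of $\cJ$ at $x_{n+1}$ is
$J(R_{n+1})$.
\end{proof}

For $n\ge1$, the ideal $J(R_n)$ of $\tilde R_n$ thus lies in the conductor. As $R_n$
is not normal, it lies in the maximal ideal of $R_n$. Localizing, we obtain
\begin{equation}\label{eq-sandwich}
J(S_n)\ne S_n,\qquad S_n+J(S_n)^{1/q_{n+1}}\subset M_n\subset S_n^{1/q_{n+1}}.
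\end{equation}
The first statement means that $\Delta$ meets the closed fiber of $W_{S_n}$.

\begin{lem}\label{lem-base-points}
Let $n\ge1$, $Z=W_{S_n}$ and $\cM=\cO_ZM_n$. Then the double dual $\cM^{**}$, which
is locally free, satisfies $\cM^{**}(-\Delta)\subset\cM$.
\end{lem}

\begin{proof}
The sheaf $\cM(-\Delta)$ is a quotient of a direct sum of copies of
$\cO_Z(-\Delta)$. So its $H^1$ vanishes by \eqref{eq-vanishing}. Since
$\cM^{**}/\cM$ has finite support, it follows that $\cM^{**}(-\Delta)$ is generated
by $\cM(-\Delta)$ and by global sections. We have
$\cM^{**}\subset\cO_Z^{1/q_{n+1}}$. So these global sections lie in
$J(S_n)^{1/q_{n+1}}$, which is contained in $M_n$.
\end{proof}

\subsection*{Reduction to the toric case}
Let $Z_n\to\Spec S_n$ be the minimal resolution. By Lemma \ref{lem-dominate}, for
$n\gg0$ the ring $S_n$ dominates the local ring of a closed point $P$ of $W^0$. It is
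then a local ring of a normal projective birational $W^0$-scheme. The minimal
resolution $W$ of that scheme is a model, and $Z_n=W_{S_n}$. We consider only such
$n\ge1$, and write $\Delta_n$ for the restriction of $\Delta$ to $Z_n$.

\begin{lem}\label{lem-chain}
The divisor $\Delta_n$ is either
\begin{enumerate}
\item a single curve, not exceptional over $S_n$, or
\item a chain $E_0+\dots+E_{s+1}$, $s\ge0$, in which exactly $E_1,\dots,E_s$ are
exceptional over $S_n$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq-sandwich}, $\Delta_n$ is not empty. By \eqref{eq-vanishing},
$H^0(\cO_{\Delta_n})$ is a quotient of the local ring $S_n$, so $\Delta_n$ is
connected. Over $\Spec\cO_{W^0,P}$, the divisor $\Delta$ is a chain whose ends are
the branches of $\Delta^0$ at $P$. These ends are not exceptional over $S_n$. So an
exceptional component of $\Delta_n$ has exactly two neighbors in $\Delta_n$. The
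closed fiber of $Z_n$ is connected and lies in a tree, so a nonexceptional component
meets it in only one point. Such a component has at most one neighbor in $\Delta_n$.
\end{proof}

\begin{lem}\label{lem-side}
For $n\gg0$, all exceptional curves of $Z_n\to\Spec S_n$ are toroidal.
\end{lem}

\begin{proof}
We show that every nontoroidal exceptional curve of $Z_{n+1}$ is, as a valuation, an
exceptional curve of $Z_n$. The nontoroidal exceptional curves then form a decreasing
sequence of finite sets, which are eventually empty by (*).

Start from $Z_n$, and repeatedly blow up points at which the torsion-free pull-back
$\cM$ of $M_n$ is not locally free. This is the elimination of the base points of
$\det M_n$, and it ends after finitely many steps in whatever order it is done. We
first blow up nodes of $\Delta$ for as long as possible, which creates only toroidal
curves. By Lemma \ref{lem-base-points}, the remaining base points are smooth points
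of $\Delta$.

At such a point, choose regular parameters $u,v$ with $\Delta=\{v=0\}$. By Lemmas
\ref{lem-base-points} and \ref{lem-one-branch}, $\det\cM$ is, up to a principal
factor, $\prod_i(v,u^{a_i})$ with $1\le a_i<\infty$. It becomes invertible after
$a:=\max a_i$ blowups at points of the strict transform of $\Delta$. They create a
chain $G_1+\dots+G_a$ of nontoroidal curves, of which only $G_a$ meets $\Delta$. The
function $v/u^a$ is not constant on $G_a$, so $G_a$ is not contracted in $Y_n$. As
the closed fiber of a model is a tree, $G_a$ separates $G_1,\dots,G_{a-1}$ from
$\Delta$.

We arrive at a resolution $Z'\to\tilde Y_n$. Its fiber over $\tilde x_{n+1}$ is
connected, and it meets $\Delta$ because $J(S_{n+1})\ne S_{n+1}$. This fiber does not
contain the last curve $G_a$ of any of the above chains. So it contains no curve of
these chains, and each of its curves is toroidal or is an exceptional curve of $Z_n$.
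The exceptional curves of the minimal resolution $Z_{n+1}$ are among them.
\end{proof}

Now fix a good index $n$ for which Lemmas \ref{lem-chain} and \ref{lem-side} hold.
Write $S=S_n$, $Z=Z_n$ and $q=q_{n+1}$. We show that $Y_n$ is normal. Since $R_{n+1}$
is a local ring of $Y_n$, this is the desired contradiction.

In case (1) of Lemma \ref{lem-chain}, there is no exceptional curve. So $S$ is regular
and $J(S)=(v)$ for a regular parameter $v$. Then $vS^{1/q}\subset M_n\subset S^{1/q}$
by \eqref{eq-sandwich}, and $Y_n$ is normal by Lemma \ref{lem-one-branch}.

In case (2), we claim that $\hat S\cong k[[\sigma^\vee\cap\Lambda]]$ as in Section
\ref{sec-toric}, with all interior monomials in $J(S)\hat S$. This is clear if $s=0$.
For $s\ge1$ it is a standard fact, and we give an argument valid in any
characteristic. Let $\Lambda$ be the group of divisors
$D=\sum_{i=0}^{s+1}w_i(D)E_i$ on $Z$ with $D\cdot E_i=0$ for $1\le i\le s$. The
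linear forms $w_i$ satisfy \eqref{eq-rays}, and any two consecutive ones form a basis
of the dual of $\Lambda$. So they span the rays of the minimal resolution $Z_\sigma$
of the toric surface of the cone $\sigma=\langle w_0,w_{s+1}\rangle$. Let $E_i'$ be
the boundary curves of $Z_\sigma$.

By (S2), there is a homomorphism $\Lambda\to K^*$, $D\mapsto\chi^D$, such that
$\chi^D$ has divisor $D$. It defines a morphism $Z\to Z_\sigma$ under which $E_i'$
pulls back to $E_i$. For $1\le i\le s$, the map $E_i\to E_i'$ has degree one, since
the point $E_i'\cap E_{i+1}'$ pulls back to the reduced point $E_i\cap E_{i+1}$. Hence
the morphism induces an isomorphism of the reduced exceptional divisors and of their
conormal bundles, and so of all their infinitesimal neighborhoods. The theorem on
formal functions gives $\hat S\cong k[[\sigma^\vee\cap\Lambda]]$. An interior monomial
vanishes along every $E_i$, so it lies in $J(S)$. This proves the claim.

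As $n$ is good, $q$ exceeds the order of the class group of $\hat S$. By
\eqref{eq-sandwich}, Proposition \ref{prop-toric} applies to
$M_n\otimes_S\hat S\subset\hat S^{1/q}$. Hence $Y_n\times_{\Spec S}\Spec\hat S$ is
normal, and so is $Y_n$. This completes the proof of Theorem \ref{thm-surface}.

\section{Proof of Corollary \ref{cor-universal}}\label{sec-universal}

Every surface over an algebraically closed field of characteristic $p$ is obtained by
base change from a surface over the algebraic closure of some
$\FF_p(t_1,\dots,t_l)$. F-blowups commute with extensions of perfect base fields
\cite[Proposition 1.2]{Y-flat}. So it is enough to treat surfaces over these countable
fields. Up to isomorphism, and for all $p$ and $l$ together, there are only countably
many of them, say $X^{(1)},X^{(2)},\dots$.

For $m\in\Zp$, consider the surfaces obtained from $X^{(1)},\dots,X^{(m)}$ by
successive F-blowups whose exponents are positive and have sum $m$. They are finite in
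number. Let $\phi(m)$ be the maximum of $\varepsilon$ over them. Suppose that
$e_{n+1}\ge\phi(e_1+\dots+e_n)$ for infinitely many $n$. Then in the tower of
$X^{(j)}$, we have $e_{n+1}\ge\varepsilon(X^{(j)}_n)$ for all such $n\ge j$. By Theorem
\ref{thm-surface}, the tower reaches a smooth surface.

\end{document}
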